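\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\disc}{\operatorname{disc}}

\begin{document}

\title[Abelian fields of moduli and CM]{Abelian varieties with complex multiplication and abelian fields of moduli}
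\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field, and let $\cA_g$ be the moduli space of principally polarized abelian varieties of dimension $g$. A CM point of $\cA_g$ whose reflex field lies in $K$ is defined over $K^{\ab}$. We prove a converse: the remaining CM points of bounded degree over $K^{\ab}$ are not Zariski dense. When $K$ has no CM subfield, for instance when $K=\Q$, we show that (i) there are only finitely many CM points of bounded degree over $K^{\ab}$, and (ii) the torsion of a $g$-dimensional CM abelian variety over a finite extension $F$ of $K^{\ab}$ is bounded by a polynomial in $[F:K^{\ab}]$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Qbar$ be the algebraic closure of $\Q$ in $\CC$, let $g\geq 1$, and let $\cA_g/\Q$ be the coarse moduli space of principally polarized abelian varieties of dimension $g$. A point $x\in\cA_g(\Qbar)$ represents a pair $(A_x,\lambda_x)$, whose field of moduli is the residue field $\Q(x)$. We call $x$ a CM point if $A_x$ has complex multiplication (always understood over $\Qbar$), and then we write $E_x$ for its reflex field.

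Let $K$ be a number field, with maximal abelian extension $K^{\ab}$. The theory of Shimura and Taniyama \cite{shimura} shows that $K(x)/K$ is abelian whenever $E_x\subseteq K$. This suggests two questions:
\begin{enumerate}
\item For which other CM points $x$ is $K(x)/K$ abelian? In particular, are there only finitely many CM points in $\cA_g(\Q^{\ab})$?
\item How large can the torsion subgroup of a CM abelian variety over $K^{\ab}$ be?
\end{enumerate}

For $g=1$ and $K=\Q$, the first question asks for the imaginary quadratic orders with one class per genus, and Chowla \cite{chowla} proved that they are finite in number. For arbitrary $g$, Tsimerman \cite{tsimerman} proved that $[\Q(x):\Q]$ grows like a power of the discriminant of $x$, and Orr and Skorobogatov \cite{OS} deduced that only finitely many CM abelian varieties of dimension $g$ are defined over number fields of a given degree. Recently Kawaguchi and Pazuki \cite{KP}, extending work of Hultberg \cite{hultberg} for $g=1$, found infinite extensions of $\Q$ that contain only finitely many moduli of simple CM abelian varieties of dimension $g$. Their method rests on a Northcott-type property of the field, which $\Q^{\ab}$ does not have.

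As for the second question, Ribet \cite{ribet} proved that $A(k\Q^{\ab})_{\tors}$ is finite for every abelian variety $A$ over a number field $k$, and Zarhin \cite{zarhin87} determined when $A(k^{\ab})_{\tors}$ is finite. These results concern one variety at a time. Silverberg \cite{silverberg88} bounded $A(k)_{\tors}$ for CM varieties in terms of $g$ and $[k:\Q]$. In dimension one, Chou \cite{chou} listed the groups $A(\Q^{\ab})_{\tors}$ for $A/\Q$, and Hamakiotes and Lozano-Robledo \cite{HLR} determined the abelian division fields of CM elliptic curves over their fields of moduli.

The purpose of this article is to answer (1) and (2) in every dimension. For $x\in\cA_g(\Qbar)$ we put
$$n_K(x)=[K^{\ab}(x):K^{\ab}],$$
and we write $\Sigma(K,g,n)$ for the set of CM points of $\cA_g$ with $n_K(x)\leq n$. Our first main theorem describes this set.

\begin{theorem}\label{thm-main1}
Let $K$ be a number field, and let $g,n\geq 1$.
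\begin{enumerate}
\item The varieties $A_x$ with $x\in\Sigma(K,g,n)$ fall into finitely many isogeny classes.
\item The points $x\in\Sigma(K,g,n)$ with $E_x\not\subseteq K$ are not Zariski dense in $\cA_g$. Moreover, $\Sigma(K,g,n)$ is Zariski dense if and only if $K$ contains the reflex field of some CM point of $\cA_g$.
\item If $K$ has no CM subfield, then $\Sigma(K,g,n)$ is finite. More precisely, for each $\varepsilon>0$ there is a constant $C=C(K,g,\varepsilon)>0$ such that every CM point $x$ of $\cA_g$ satisfies
$$[K^{\ab}(x):K^{\ab}]\geq C\,[\Q(x):\Q]^{1-\varepsilon}.$$
\end{enumerate}
\end{theorem}

Neither the hypothesis on $K$ nor the $\varepsilon$ can be removed from part (3); see Section \ref{sec-examples}. The theorem also applies to unpolarized varieties, and to the values of a single Siegel modular function.

\begin{corollary}\label{cor-main}
Let $K$ be a number field, and let $g,n\geq 1$.
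\begin{enumerate}
\item Suppose that $K$ has no CM subfield. Up to $\Qbar$-isomorphism, only finitely many CM abelian varieties of dimension $g$, and only finitely many curves of genus $g$ with CM Jacobian, have a model over an extension of $K^{\ab}$ of degree at most $n$.
\item Let $f$ be a non-constant rational function on $\cA_g$, defined over $\Qbar$. The CM points $x$ with $f(x)\in K^{\ab}$ and $E_x\not\subseteq K$ are not Zariski dense.
\end{enumerate}
\end{corollary}

Our second main theorem is a uniform version of Ribet's theorem for CM abelian varieties, with a polynomial bound.

\begin{theorem}\label{thm-main2}
Let $K$ be a number field with no CM subfield, and let $g\geq 1$. There are constants $C=C(K,g)$ and $\kappa=\kappa(g)$ such that
$$\#A(F)_{\tors}\leq C\,[F:K^{\ab}]^{\kappa}$$
for every finite extension $F/K^{\ab}$ and every CM abelian variety $A/F$ of dimension $g$.
\end{theorem}

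For example, the torsion of $g$-dimensional CM abelian varieties is bounded over all cyclotomic fields at once.

The results above are unconditional, but their constants depend on the field $K$. We can make them depend on the degree of $K$ alone only under the following hypothesis:
\begin{itemize}
\item[(H)] There is a constant $B<1$ such that no Dedekind zeta function vanishes in the half-plane $\operatorname{Re}(s)>B$.
\end{itemize}
A proof of (H) is given in a preprint of Liu \cite[Theorem 17.1]{liu}, which extends \cite{openai}. As this work is very recent, we keep (H) as a hypothesis, and we use it only in the next theorem. Let $\Q^{\tr}$ be the field of all totally real numbers, and let $\Q^{(d)}$ be the compositum of all number fields of degree at most $d$.

\begin{theorem}\label{thm-main3}
Assume \textup{(H)}, and let $g,d,n\geq 1$. Let $\Omega$ be $\Q^{\tr}$, or $\Q^{(d)}$, or $K^{\ab}$ for a number field $K$ of degree at most $d$ with no CM subfield. Then the CM points of $\cA_g$ of degree at most $n$ over $\Omega$ lie in a finite set that depends only on $g$, $d$, and $n$. Moreover, if $[F:\Omega]\leq n$ and $A/F$ is a CM abelian variety of dimension $g$, then $\#A(F)_{\tors}$ is bounded in terms of $g$, $d$, and $n$.
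\end{theorem}

The deep input to Theorems \ref{thm-main1} and \ref{thm-main2} is Tsimerman's bound. We combine it with the fact that complex conjugation acts by inversion on the relevant Galois groups, so that any quotient on which it acts trivially is killed by $2$. This is the mechanism of classical genus theory; it is used for ring class fields in \cite{kuhne}, and for division fields in \cite[Lemma 3.3]{HLR}. We use Zarhin's trick as in \cite{OS}. For Theorem \ref{thm-main2}, we convert a torsion point of large order into a CM point of large discriminant in $\cA_{16g}$.

\subsection{Structure of the paper}
Section \ref{sec-examples} gives examples that show the limits of the main theorems. In Section \ref{sec-background} we recall what we need about CM points and prove some preliminary lemmas. In Section \ref{sec-abelianpart} we bound the part of the field of moduli that is abelian over $K$. We prove Theorem \ref{thm-main1} and Corollary \ref{cor-main} in Section \ref{sec-proof1}, Theorem \ref{thm-main2} in Section \ref{sec-torsion}, and Theorem \ref{thm-main3} in Section \ref{sec-uniform}.

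\section{Examples}\label{sec-examples}

Throughout this section $A_1$ and $A_2$ denote the elliptic curves $y^2=x^3+x$ and $y^2=x^3+1$.

\subsection{Fields with no CM subfield}
\begin{itemize}
\item A number field with a real place has no CM subfield. Neither does the totally complex quartic field defined by $X^4-X+1$, since it has no quadratic subfield.
\item Let $K=\Q$, and let $j$ be a singular modulus whose discriminant is fundamental, with $t$ prime factors. By genus theory, $n_{\Q}(j)=[\Q(j):\Q]/2^{t-1}$. Hence Theorem \ref{thm-main1}(3) fails with $\varepsilon=0$.
\item Let $\ell$ be an odd prime, and let $F=\Q^{\ab}(A_1[\ell])$. Then $[F:\Q^{\ab}]\leq \ell+1$, while $A_1^g(F)$ has at least $\ell^{2g}$ torsion points. Hence $\kappa(g)\geq 2g$ in Theorem \ref{thm-main2}.
\end{itemize}

\subsection{Fields with a CM subfield}
\begin{itemize}
\item Suppose that $K$ contains a CM field $K_1$. The reflex of a CM type of $K_1$ has its own reflex field inside $K_1$. Thus $\Sigma(K,g,1)$ is Zariski dense for some $g$.
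\item Let $K=\Q(\zeta_5)$. The simple CM abelian varieties with reflex field in $K$ are those isogenous to the Jacobian of $y^2=x^5+1$. Therefore $\Sigma(K,g,n)$ is Zariski dense exactly when $g$ is even.
\item Let $K=\Q(i)$. The products $A\times A_2$, with $A$ isogenous to $A_1$, give infinitely many points of $\Sigma(K,2,1)$ with reflex field $\Q(i,\sqrt{-3})\not\subseteq K$. So the non-dense set in Theorem \ref{thm-main1}(2) can be infinite.
\end{itemize}

\section{Background and Preliminary Results}\label{sec-background}

We write $G_k=\Gal(\Qbar/k)$ for a subfield $k\subseteq\Qbar$, and $c\in G_\Q$ for complex conjugation. The number of primes dividing an integer $D$ is $\omega(D)$. We fix an integer $w=w(g)\geq 1$ that kills every element of finite order of $\GL(4g^2,\Q)$.

Let $A/\Qbar$ be a CM abelian variety of dimension $g$, and put $\End^0(A)=\End(A)\otimes\Q$. We attach the following objects to $A$.
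\begin{itemize}
\item The lattice $\Lambda=H_1(A(\CC),\Z)$, and the space $V=\Lambda\otimes\Q$.
\item The center $Z$ of $\End^0(A)$. It is a product of CM fields, of dimension at most $2g$. We write $\OO_Z$ for its maximal order and $z\mapsto z^\dagger$ for its complex conjugation, which is the restriction of every Rosati involution $\dagger$.
\item The center $R=Z\cap\End(\Lambda)$ of $\End(A)$, and $\Delta=|\disc R|\geq 3$.
\item The CM type $\Phi\subseteq\Hom(Z,\Qbar)$, which consists of the characters of $Z$ that occur in the tangent space of $A$. The reflex field is the fixed field of the stabilizer of $\Phi$ in $G_\Q$.
\item The field $L$ generated by the images of all $\varphi\in\Hom(Z,\Qbar)$. It is a Galois CM field containing the reflex field, it is unramified outside $\Delta$, and its degree divides $2^gg!$.
\item The reflex norm $r\colon L^\times\to Z^\times$. This is the morphism of algebraic tori over $\Q$ given by
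\begin{equation}\label{eq-reflex}
\varphi(r(a))=\prod_{\tau\in\Gal(L/\Q),\ \tau^{-1}\varphi\in\Phi}\tau(a)\qquad\text{for all }\varphi\in\Hom(Z,L).
\end{equation}
It satisfies $r(ca)=r(a)^\dagger$ and $r(a)r(a)^\dagger=N_{L/\Q}(a)$.
\end{itemize}
Note that $Z$, $\Phi$, $L$, and $r$ depend only on the isogeny class of $A$. When $A=A_x$, we add a subscript $x$ if needed, and we let $\Psi$ be the Riemann form of $\lambda_x$. Let $\mathbb I_L$ be the group of finite id\`eles of $L$, and let $s\mapsto[s]$ be the Artin map from $\mathbb I_L$ onto $\Gal(L^{\ab}/L)$, with its sign normalized so that the main theorem of complex multiplication reads as follows.

\begin{theorem}[\cite{shimura}; see {\cite[\S\S 11--14]{milne}}]\label{thm-cm}
Let $x$ be a CM point. Then $E_x(x)/E_x$ is abelian. Let $s\in\mathbb I_L$, and let $t$ be the positive rational number that generates the ideal of $N_{L/\Q}(s)$. Then $[s]x$ is represented by the complex torus $(V\otimes\R)/r(s)\Lambda$ with the Riemann form $t^{-1}\Psi$.
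\end{theorem}

Let $H_x=\{s\in\mathbb I_L:[s]x=x\}$, so that $\Gal(L(x)/L)\cong\mathbb I_L/H_x$.

\begin{lemma}\label{lem-classfield}
Let $x$ be a CM point.
\begin{enumerate}
\item The extension $L(x)/L$ is unramified above every prime $p\nmid[\OO_Z:R]$, and in particular above every $p\nmid\Delta$.
\item Let $\gamma\in G_\Q$ act as $c$ on $L$, and let $\sigma\in G_L$. Then $\gamma\sigma\gamma^{-1}\sigma$ acts trivially on $L(x)$. Equivalently, $s\cdot cs\in H_x$ for all $s\in\mathbb I_L$.
\item If $s\in H_x$, then there is $\alpha\in\End^0(A_x)$ with $\alpha\Lambda=r(s)\Lambda$ and $\alpha^\dagger\alpha=t$, where $t$ is as in Theorem \ref{thm-cm}.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p$ as in (1), the map $r$ sends $(\OO_L\otimes\Z_p)^\times$ into $(\OO_Z\otimes\Z_p)^\times=(R\otimes\Z_p)^\times$, which preserves $\Lambda\otimes\Z_p$. Thus $H_x$ contains the local units above $p$.

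For (2), the id\`ele $r(s\cdot cs)=N_{L/\Q}(s)$ is an id\`ele of $\Q$, so it carries $\Lambda$ to a rational multiple of $\Lambda$. Hence $s\cdot cs\in H_x$. The two formulations agree because $[\gamma s]=\gamma[s]\gamma^{-1}$.

For (3), take $\alpha$ to be the automorphism of $V$ induced by an isomorphism between the polarized varieties that represent $x$ and $[s]x$.
\end{proof}

The next two lemmas bring in the field $K$.

\begin{lemma}\label{lem-gamma}
Let $K$ be a number field with no CM subfield, and let $L$ be a Galois CM field. Then some $\gamma\in G_K$ acts as $c$ on $L$.
\end{lemma}

\begin{proof}
A subfield of $L$ is either CM or totally real, so $K\cap L$ is totally real. Hence $c|_L$ lies in $\Gal(L/K\cap L)$, which is the image of $G_K$.
\end{proof}

\begin{lemma}\label{lem-commutator}
Let $[K:\Q]\leq d$, let $x\in\Sigma(K,g,n)$, and let $\gamma\in G_K$. Then $(\gamma s/s)^{d!\,n!}\in H_x$ for all $s\in\mathbb I_L$.
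\end{lemma}

\begin{proof}
Let $\sigma\in G_L$ be a lift of $[s]$. Since $G_K$ has index at most $d$ in $G_\Q$, we have $\sigma^{d!}\in G_K$. The commutator $\gamma\sigma^{d!}\gamma^{-1}\sigma^{-d!}$ therefore fixes $K^{\ab}$. As $x$ has at most $n$ conjugates over $K^{\ab}$, the $n!$-th power of this commutator fixes $x$. Finally, the commutator lies in $G_L$ and acts on $L^{\ab}$ as $[\gamma s/s]^{d!}$.
\end{proof}

We will use three standard facts about fields of definition.
\begin{itemize}
\item[(F1)] Each pair $(A_x,\lambda_x)$ has a model over an extension of $\Q(x)$ of degree at most $3^{4g^2}$, over which all its endomorphisms are defined. Indeed, one lifts $x$ to the fine moduli space with full level $3$ structure and applies \cite{silverberg92}.
\item[(F2)] If $A$ is an abelian variety over a field $k$, then $(A\times A^\vee)^4$ has a principal polarization over $k$. This is Zarhin's trick \cite{zarhin85}.
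\item[(F3)] An abelian variety has finitely many abelian subvarieties up to isomorphism \cite{LOZ}.
\end{itemize}

Last, we state the results of Tsimerman and of Orr and Skorobogatov. In part (2) we have used (F1) to pass from fields of definition to fields of moduli.

\begin{theorem}[{\cite[\S 5]{tsimerman}, \cite[Prop.~2.4]{OS}}]\label{thm-tsimerman}
Let $g\geq 1$.
\begin{enumerate}
\item There is $b_g>0$ such that $\Delta_x\ll_g[\Q(x):\Q]^{b_g}$ for all CM points $x$ of $\cA_g$.
\item For each $d$, only finitely many CM points $x$ of $\cA_g$ have $[\Q(x):\Q]\leq d$.
\item The Andr\'e--Oort conjecture holds for $\cA_g$: a closed subvariety contains finitely many maximal special subvarieties.
\end{enumerate}
\end{theorem}

\section{The abelian part of the field of moduli}\label{sec-abelianpart}

In this section we compare $n_K(x)$ with $[\Q(x):\Q]$. The point is to count characters of the fixed field $K$, rather than characters of the varying field $L$, whose class group may have large torsion subgroups. Let $h^+$ be the narrow class number of $K$.

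\begin{lemma}\label{lem-count}
Let $K$ be a number field of degree $d$, and let $m,D\geq 1$. The number of characters of $G_K$ of order dividing $m$ that are unramified at all finite primes not dividing $D$ is at most $h^+m^{d(d+1)\omega(D)}$.
\end{lemma}

\begin{proof}
By class field theory, such a character is determined, up to a character of the narrow class group, by its restrictions to the groups $\OO_{K_v}^\times$ for $v\mid D$. There are at most $d\,\omega(D)$ of these groups, and each is topologically generated by $d+1$ elements.
\end{proof}

\begin{prop}\label{prop-genus}
Let $K$ be a number field and let $g\geq 1$. There is a constant $C_1=C_1(K,g)$ with the following property. Let $x$ be a CM point of $\cA_g$, and suppose that either
\begin{enumerate}
\item[(a)] $K$ has no CM subfield, or
\item[(b)] $R_x$ is the maximal order of $Z_x$.
\end{enumerate}
Then $[\Q(x):\Q]\leq C_1^{\,\omega(\Delta_x)}\,n_K(x)$.
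\end{prop}

\begin{proof}
Put $F=KL$, $M=F(x)$, and $M_0=M\cap FK^{\ab}$. The extension $F/K$ is Galois, of degree $e$ dividing $2^gg!$, and $M/F$ is abelian. Hence
$$[M:M_0]=[FK^{\ab}(x):FK^{\ab}]\leq n_K(x),$$
and so
\begin{equation}\label{eq-degree}
[\Q(x):\Q]\leq 2^gg!\,[K:\Q]\,[M_0:F]\,n_K(x).
\end{equation}

Let $\xi$ be a character of $\Gal(M_0/F)$, regarded as a character of $G_F$. It factors through $\Gal(FK^{\ab}/F)$, which is an open subgroup of $\Gal(K^{\ab}/K)$. Thus $\xi$ is the restriction of a character $\eta$ of $G_K$. Both $F/K$ and $M/F$ are unramified at the finite primes not dividing $\Delta_x$, by Lemma \ref{lem-classfield}(1), and therefore so is $\eta$. We now bound the order of $\eta$.

\begin{itemize}
\item[(a)] Choose $\gamma\in G_K$ as in Lemma \ref{lem-gamma}, and let $\sigma\in G_F$. The element $\gamma\sigma\gamma^{-1}\sigma$ fixes $K$, and it fixes $L(x)$ by Lemma \ref{lem-classfield}(2). So it fixes $M$, and
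$$\xi(\sigma)^2=\eta(\gamma\sigma\gamma^{-1}\sigma)=1.$$
Since $e$-th powers of elements of $G_K$ lie in $G_F$, we get $\eta^{2e}=1$.

\item[(b)] Here $M/F$ is unramified at all finite primes, by Lemma \ref{lem-classfield}(1). If $\sigma\in G_K$ lies in the inertia group of a finite prime, then $\sigma^e$ lies in an inertia group of $G_F$, and so $\eta(\sigma)^e=1$. Thus $\eta^e$ is a character of the narrow class group, and $\eta^{eh^+}=1$.
\end{itemize}

In both cases the order of $\eta$ divides $m=2^{g+1}g!\,h^+$. Different characters $\xi$ have different extensions $\eta$, so Lemma \ref{lem-count} gives
$$[M_0:F]\leq h^+m^{d(d+1)\omega(\Delta_x)},\qquad d=[K:\Q].$$
Since $\omega(\Delta_x)\geq 1$, the proposition follows from \eqref{eq-degree}.
\end{proof}

\begin{corollary}\label{cor-degree}
Let $\varepsilon>0$. Under either hypothesis of Prop.~\ref{prop-genus}, we have
$$n_K(x)\gg_{K,g,\varepsilon}[\Q(x):\Q]^{1-\varepsilon}.$$
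In particular, only finitely many such points $x$ have $n_K(x)\leq n$.
\end{corollary}

\begin{proof}
For every $\delta>0$ we have $C_1^{\,\omega(D)}\ll_{C_1,\delta}D^{\delta}$, because $C_1\leq p^\delta$ for all but finitely many primes $p$. Taking $\delta=\varepsilon/b_g$ and using Theorem \ref{thm-tsimerman}(1), we obtain $C_1^{\,\omega(\Delta_x)}\ll[\Q(x):\Q]^\varepsilon$. The inequality now follows from Prop.~\ref{prop-genus}, and the finiteness from Theorem \ref{thm-tsimerman}(2).
\end{proof}

\section{Proof that the points with $E_x\not\subseteq K$ are not dense}\label{sec-proof1}

When $K$ has a CM subfield, Corollary \ref{cor-degree} only applies to maximal orders. This is enough to control isogeny classes.

\begin{prop}\label{prop-isogeny}
Let $K$ be a number field. The varieties $A_x$ with $x\in\Sigma(K,g,n)$ fall into finitely many isogeny classes.
\end{prop}

\begin{proof}
Let $x\in\Sigma(K,g,n)$. By (F1), there is a model $A$ of $A_x$, with all its endomorphisms, over an extension $k$ of $K^{\ab}$ of degree at most $3^{4g^2}n$. The set $\mathfrak f=\Delta\OO_Z$ is an ideal of $R$, and $A'=A/A[\mathfrak f]$ is defined over $k$. Its lattice
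$$\Lambda'=\{v\in V:\mathfrak fv\subseteq\Lambda\}$$
is stable under $\OO_Z$. The dual of $A'$ corresponds to the dual lattice of $\Lambda'$ with respect to $\Psi$, which is stable under $\OO_Z^\dagger=\OO_Z$.

By (F2), the variety $(A'\times A'^\vee)^4$ gives a point $y\in\Sigma(K,8g,3^{4g^2}n)$, and we have just seen that $R_y$ is a maximal order. By Corollary \ref{cor-degree} there are finitely many such points $y$. Since $A_y$ is isogenous to $A_x^8$, it determines the isogeny class of $A_x$.
\end{proof}

Inside one isogeny class, we shall produce an endomorphism of bounded degree.

\begin{prop}\label{prop-endomorphism}
Fix an isogeny class of CM abelian varieties of dimension $g$ whose reflex field is not contained in $K$. There is an integer $t\geq 1$ such that, for every $x\in\Sigma(K,g,n)$ in this class, $A_x$ has an endomorphism $\theta\notin\Z$ with $\theta^\dagger\theta=t^2$.
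\end{prop}

\begin{proof}
By choosing isogenies, we identify the data $(Z,\Phi,L,r)$ of all members of the class. By hypothesis there is $\gamma\in G_K$ with $\gamma\Phi\neq\Phi$. Define a morphism of tori by
$$\rho(a)=r(\gamma a)/r(a).$$
By \eqref{eq-reflex}, the map $a\mapsto r(\gamma a)$ is the reflex norm of the type $\gamma^{-1}\Phi$, and a type can be read off from its reflex norm. Hence $\rho$ is non-trivial. Also $\rho(a)\rho(a)^\dagger=1$. Put $d=[K:\Q]$ and $m=d!\,n!\,w$.

We claim that, for every $x$ as in the statement and every prime $p$,
\begin{equation}\label{eq-units}
\rho(s)^m\in R_x\otimes\Z_p\qquad\text{for all }s\in(\OO_L\otimes\Z_p)^\times.
\end{equation}
Regard $s$ as an id\`ele with component $1$ away from $p$, and put $u=\rho(s)^{d!\,n!}$. By Lemmas \ref{lem-commutator} and \ref{lem-classfield}(3), there is $\alpha\in\End^0(A_x)$ with $u\Lambda=\alpha\Lambda$ and $\alpha^\dagger\alpha=1$. As $u$ commutes with $\alpha$, we have $u^i\Lambda=\alpha^i\Lambda$ for all $i\geq 1$. Now $u$ lies in the compact group $(\OO_Z\otimes\Z_p)^\times$, in which the stabilizer of $\Lambda$ is open. So $\alpha^i\Lambda=\Lambda$ for some $i\geq 1$. Then $\alpha^i$ is an automorphism of $(A_x,\lambda_x)$, and so $\alpha$ has finite order. It follows that $\alpha^w=1$ and $u^w\Lambda=\Lambda$, which proves \eqref{eq-units}.

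Since $\rho^{2m}$ is non-trivial, and the rational points of a torus are Zariski dense, we can choose $a\in L^\times$ such that $\beta=\rho(a)^m$ has $\beta^2\neq 1$. Then $\beta^\dagger\beta=1$, so $\beta\notin\Q$. We consider two cases.
\begin{itemize}
\item If $a$ is a unit above $p$, then $\beta\in R_x\otimes\Z_p$ by \eqref{eq-units}.
\item Let $p$ be one of the finitely many other primes. The group $(\OO_L\otimes\Z_p)^\times$ is Zariski dense in $(L\otimes\Q_p)^\times$. Thus a $\Q_p$-linear form on $Z\otimes\Q_p$ that vanishes at all the elements $\rho(s)^m$ in \eqref{eq-units} also vanishes at $\beta$. So $\beta$ is a $\Q_p$-linear combination of these elements, and $p^{k_p}\beta\in R_x\otimes\Z_p$ for some $k_p\geq 0$ that does not depend on $x$.
\end{itemize}
Let $t=\prod p^{k_p}$. Then $\theta=t\beta$ lies in $R_x$ and has the required properties.
\end{proof}

\begin{lemma}\label{lem-closed}
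Let $t\geq 1$. The points $x\in\cA_g(\CC)$ such that $A_x$ has an endomorphism $\theta\notin\Z$ with $\theta^\dagger\theta=t^2$ are not Zariski dense.
\end{lemma}

\begin{proof}
Let $\mathcal X\to S$ be the universal family with full level $3t^2$ structure. The kernel of $\theta$ is one of the finitely many maximal isotropic subgroups $G\subseteq\mathcal X[t^2]$, and $\theta$ induces an isomorphism of principally polarized varieties from a fiber of $\mathcal X/G$ to the corresponding fiber of $\mathcal X$. For each $G$, the scheme of such isomorphisms is finite over $S$, and by rigidity the condition $\theta\neq\pm t$ is open and closed on it. Hence the locus in the statement is Zariski closed. It does not contain the points with $\End(A_x)=\Z$.
\end{proof}

We can now prove the first main theorem.

\begin{proof}[Proof of Theorem \ref{thm-main1}]
Part (1) is Prop.~\ref{prop-isogeny}, and part (3) is Corollary \ref{cor-degree}.

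For part (2), the points of $\Sigma(K,g,n)$ with $E_x\not\subseteq K$ lie in finitely many isogeny classes. Those in each class are not dense, by Prop.~\ref{prop-endomorphism} and Lemma \ref{lem-closed}. This proves the first assertion, and one direction of the second.

Conversely, suppose that $E_x\subseteq K$ for some CM point $x$. Every point isogenous to $x$ has the same reflex field, so it lies in $\cA_g(K^{\ab})$ by Theorem \ref{thm-cm}. These points are dense in $\cA_g(\CC)$, because $\Sp(2g,\Q)$ is dense in $\Sp(2g,\R)$.
\end{proof}

For the corollary we need one more lemma, which is an instance of Scanlon's automatic uniformity \cite{scanlon}. We give a direct proof.

\begin{lemma}\label{lem-fibers}
Let $U\subseteq\cA_g$ be a dense open subset, and let $f$ be a non-constant regular function on $U$. There are a proper closed subset $W\subseteq\cA_g$ and a constant $C_2$ such that, for each CM point $x\in U\setminus W$, at most $C_2$ CM points $y\in U$ satisfy $f(y)=f(x)$.
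\end{lemma}

\begin{proof}
Let $Y$ be the closure in $\cA_g\times\cA_g$ of $\{(x,y)\in U\times U:f(x)=f(y)\}$. We apply Theorem \ref{thm-tsimerman}(3) through the finite map $\cA_g\times\cA_g\to\cA_{2g}$. It shows that the CM points of $Y\cap(U\times U)$ lie on finitely many special subvarieties $Y_i\subseteq Y$, each of which meets $U\times U$. It suffices to show that if $Y_i$ dominates the first factor, then $\dim Y_i=\dim\cA_g$.

Let $H\subseteq\Sp_{2g}\times\Sp_{2g}$ be the connected semisimple group that defines such a $Y_i$. Its first projection is surjective, so $H$ is an almost direct product $H_1H_2$, where $H_1$ is isogenous to $\Sp_{2g}$ and $H_2\subseteq\{1\}\times\Sp_{2g}$. If the second projection of $H_1$ were trivial, then $Y_i$ would be of the form $\cA_g\times S$, and $f$ would be constant. So this projection is surjective. Since $H_2$ commutes with $H_1$, it is trivial, and $\dim Y_i=\dim\cA_g$.
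\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
If $A$ is as in (1), then $(A\times A^\vee)^4$ gives a point of the finite set $\Sigma(K,8g,n)$, by (F2). By (F3) there are finitely many possibilities for $A$. The statement about curves follows from Theorem \ref{thm-main1}(3) and Torelli's theorem.

For (2), let $U$ be the domain of $f$, and let $k$ be a number field over which $U$ and $f$ are defined. Let $x\in U\setminus W$ be a CM point. Its conjugates over $k(f(x))$ are CM points of $U$ at which $f$ takes the same value, so $[k(x):k(f(x))]\leq C_2$ by Lemma \ref{lem-fibers}. If $f(x)\in K^{\ab}$, it follows that $n_K(x)\leq C_2[k:\Q]$. Now Theorem \ref{thm-main1}(2) applies.
\end{proof}

\section{Torsion points over abelian extensions}\label{sec-torsion}

In this section we prove Theorem \ref{thm-main2}. We glue a CM abelian variety to a conjugate of itself along a torsion point, and we detect the order of the point in the discriminant of the result. We begin with a lemma on orders.

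\begin{lemma}\label{lem-order}
Let $R$ be an order in a product $Z$ of CM fields, and let $I\subseteq Z$ be the $R$-module generated by the elements $z-z^\dagger$ with $z\in R$. Then $(\disc R)^2\in I$.
\end{lemma}

\begin{proof}
Let $(z_j)$ be a $\Z$-basis of $R$, and let $\delta=\det(\varphi(z_j))$, where $\varphi$ runs over $\Hom(Z,\Qbar)$. Thus $\delta^2=\disc R$. Fix $\varphi$, and subtract the row of $c\varphi$ from the row of $\varphi$. This shows that $\delta$ lies in the ideal of the ring of all algebraic integers generated by the numbers $\varphi(z_j-z_j^\dagger)$. Hence $\disc R\in\varphi(I\OO_Z)$. As this holds for every $\varphi$, we have $\disc R\in I\OO_Z$. Since $(\disc R)\OO_Z\subseteq R$, we conclude that $(\disc R)^2\in IR=I$.
\end{proof}

\begin{prop}\label{prop-glue}
Let $\Omega\subseteq F\subseteq\Qbar$ be fields with $[F:\Omega]\leq n$. Let $A/F$ be a CM abelian variety of dimension $g$, and let $P\in A(F)$ be a point of order $N$. Suppose that some $\gamma\in G_\Q$ satisfies $\gamma\Omega=\Omega$ and acts as $c$ on the field $L$ of $A$. Then there is a CM point $y$ of $\cA_{16g}$ such that
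$$[\Omega(y):\Omega]\leq n^2\qquad\text{and}\qquad N\mid\Delta_y^2.$$
\end{prop}

\begin{proof}
Let $A'=\gamma A$ and $P'=\gamma P$. We let $z\in Z$ act on $A'$, up to isogeny, by $\iota(z)=\gamma(z^\dagger)$. The eigenvalues of $\iota(z)$ on the tangent space of $A'$ are
$$\gamma(\varphi(z^\dagger))=\varphi(z),\qquad\varphi\in\Phi,$$
with the same multiplicities as for $A$. The rational Hodge structure of a CM abelian variety is determined by $Z$, $\Phi$, and these multiplicities. Hence there is a $Z$-equivariant isogeny $A\to A'$ over $\Qbar$, and the center of $\End^0(A\times A')$ is $\{(z,\iota(z)):z\in Z\}$. We identify this center with $Z$.

The variety
$$X=(A\times A')/\langle(P,P')\rangle$$
is defined over the compositum of $F$ and $\gamma F$, which has degree at most $n^2$ over $\Omega$. By (F2), the variety $(X\times X^\vee)^4$ gives a CM point $y$ of $\cA_{16g}$ with $[\Omega(y):\Omega]\leq n^2$. The ring $R_y$ is an order in $Z$.

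Let $z\in R_y$. Being central, $z$ preserves every abelian subvariety of $(X\times X^\vee)^4$. Since $P$ and $P'$ have the same order, the maps $A\to X$ and $A'\to X$ are injective. Therefore $z\in\End(A)$ and $\iota(z)\in\End(A')$, and the latter means that $z^\dagger\in\End(A)$. Moreover, $(z,\iota(z))$ descends to $X$, so it preserves $\langle(P,P')\rangle$. Thus
$$\big(zP,\ \gamma(z^\dagger P)\big)=\big(kP,\ \gamma(kP)\big)$$
for some integer $k$, and so $(z-z^\dagger)P=0$. It follows that the module $I$ of Lemma \ref{lem-order}, for $R=R_y$, lies in $\End(A)$ and kills $P$. Hence $\Delta_y^2P=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main2}]
Let $n=[F:K^{\ab}]$, and let $P\in A(F)$ have order $N$. The element $\gamma\in G_K$ of Lemma \ref{lem-gamma} preserves $K^{\ab}$, so Prop.~\ref{prop-glue} gives a CM point $y$ of $\cA_{16g}$ with $n_K(y)\leq n^2$ and $N\leq\Delta_y^2$.

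Theorem \ref{thm-main1}(3), with $\varepsilon=1/2$, gives $[\Q(y):\Q]\ll_{K,g}n^4$. By Theorem \ref{thm-tsimerman}(1), we obtain $N\ll_{K,g}n^{8b_{16g}}$. A subgroup of $(\Q/\Z)^{2g}$ whose elements have order at most $N_0$ has at most $N_0^{2g}$ elements. So the theorem holds with $\kappa=16g\,b_{16g}$.
\end{proof}

\section{Uniformity in the base field}\label{sec-uniform}

In this section we assume (H), with $B\geq 1/2$ as we may, and we prove Theorem \ref{thm-main3}. The use of small split primes to bound Galois orbits of CM points is due to Edixhoven and Yafaev (see \cite{yafaev}). Related applications of zero-free half-planes to class groups appear in \cite{FSW}.

\begin{lemma}\label{lem-prime}
Let $x$ be a CM point of $\cA_g$. There is a prime $q\nmid\Delta_x$ that splits completely in $L_x$ and satisfies $q\ll_g(\log\Delta_x)^{1/(1-B)}$.
\end{lemma}

\begin{proof}
The field $L$ has bounded degree and is unramified outside $\Delta$, so $\log|\disc L|\ll_g\log\Delta$. Fix a smooth function $\phi\geq 0$ with support in $[1,2]$ and integral $1$. By (H), the explicit formula, and the standard count of zeros \cite[Ch.~5]{IK}, we have
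$$\sum_{\mathfrak p}\sum_{k\geq 1}(\log N\mathfrak p)\,\phi(N\mathfrak p^k/T)=T+O_g(T^B\log\Delta)$$
for $T\geq 2$, where $\mathfrak p$ runs over the primes of $L$. The terms in which $N\mathfrak p^k$ is not a prime number contribute $O_g(T^{1/2}\log T)$. Those in which it is a prime dividing $\Delta$ contribute $O_g(\log\Delta)$. If $T$ is a large enough multiple of $(\log\Delta)^{1/(1-B)}$, some other term is non-zero. Since $L/\Q$ is Galois, that term gives the prime $q$.
\end{proof}

\begin{prop}\label{prop-exponent}
Let $g,m\geq 1$. There are finitely many CM points $x$ of $\cA_g$ such that $\Gal(L_x(x)/L_x)$ is killed by $m$.
\end{prop}

\begin{proof}
Let $q$ be as in Lemma \ref{lem-prime}, let $\mathfrak q$ be a prime of $L$ above $q$, and let $s$ be an id\`ele that is a uniformizer at $\mathfrak q$ and $1$ elsewhere. Then $s^m\in H_x$. By Lemma \ref{lem-classfield}(3), there is $\alpha\in\End^0(A_x)$ with $\alpha\Lambda=r(s)^m\Lambda$ and $\alpha^\dagger\alpha=q^m$.

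Since $r(s)$ is central, the lattices $\Lambda$ and $\alpha\Lambda$ have the same ring of multipliers in $\End^0(A_x)$. So conjugation by $\alpha$ preserves $\End(A_x)$. It also preserves the positive definite form $\operatorname{Tr}(\theta\theta^\dagger)$, and therefore it has finite order. Hence $\pi=\alpha^w$ lies in $Z$. As $R$ is maximal at $q$, we have $\pi\Lambda=r(s)^{mw}\Lambda\subseteq\Lambda$, so $\pi\in R$. By \eqref{eq-reflex},
$$\varphi(\pi)\OO_L=\prod_{\tau\in S_\varphi}\tau(\mathfrak q)^{mw},\qquad\text{where }S_\varphi=\{\tau\in\Gal(L/\Q):\tau^{-1}\varphi\in\Phi\}.$$

We claim that the sets $S_\varphi$ are pairwise distinct. Indeed, $S_\varphi$ determines the restriction of $\varphi$ to the Mumford--Tate torus of $A_x$, which is generated by the Galois conjugates of the Hodge cocharacter. This torus spans a commutative semisimple subalgebra of $\End(V)$ with commutant $\End^0(A_x)$, and that subalgebra must be $Z$. This proves the claim.

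The primes $\tau(\mathfrak q)$ are distinct, so the numbers $\varphi(\pi)$ are distinct, and $\Z[\pi]$ has finite index in $R$. Since $|\varphi(\pi)|=q^{mw/2}$, we get
$$\Delta_x\leq|\disc\Z[\pi]|\leq(2q^{mw/2})^{4g^2}.$$
The right-hand side is at most a constant times a fixed power of $\log\Delta_x$. Thus $\Delta_x$ is bounded, and there are finitely many possibilities for $L$. By Lemma \ref{lem-classfield}(1) and Lemma \ref{lem-count}, applied to $L$, the degree $[L(x):L]$ is bounded as well. The result follows from Theorem \ref{thm-tsimerman}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main3}]
Let $x$ be a CM point with $[\Omega(x):\Omega]\leq n$. The $n!$-th power of any element of $G_\Omega$ fixes $x$. We claim that $\Gal(L(x)/L)$ is killed by $2\,d!\,n!$. Let $\sigma\in G_L$.
\begin{enumerate}
\item If $\Omega=\Q^{\tr}$, then $c\sigma c^{-1}\sigma^{-1}$ is a product of two complex conjugations, so it lies in $G_\Omega$. By Lemma \ref{lem-classfield}(2), it acts on $L(x)$ as $\sigma^{-2}$.
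\item If $\Omega=\Q^{(d)}$, then $\sigma^{d!}\in G_\Omega$.
\item If $\Omega=K^{\ab}$, we apply Lemma \ref{lem-commutator} with $\gamma$ as in Lemma \ref{lem-gamma}. By Lemma \ref{lem-classfield}(2), we have $\gamma s/s\equiv s^{-2}$ modulo $H_x$ for all $s\in\mathbb I_L$.
\end{enumerate}
In each case the claim follows, and Prop.~\ref{prop-exponent} gives the first assertion.

For the second assertion we apply Prop.~\ref{prop-glue}, with $\gamma=c$ in cases (1) and (2), and with $\gamma$ as in Lemma \ref{lem-gamma} in case (3). By the first assertion, the resulting point $y$ lies in a finite set that depends only on $g$, $d$, and $n$. This bounds the order of every torsion point of $A(F)$, and hence $\#A(F)_{\tors}$.
\end{proof}

\end{document}
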